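\documentclass[11pt]{amsart}
\title[Extensions between variations of Hodge structures]
{Finiteness of extensions between variations of Hodge structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amssymb}
\usepackage{amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{prothm}{Theorem (Prototype)}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\V}{\mathcal V}
\newcommand{\OO}{\mathcal O}
\newcommand{\g}{\mathfrak g}
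\newcommand{\fa}{\mathfrak a}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fs}{\mathfrak s}
\newcommand{\bg}{\mathbf g}
\newcommand{\bp}{\mathbf p}
\newcommand{\E}{\mathbf E}
\newcommand{\U}{\mathbf U}
\newcommand{\Ad}{{\rm Ad}}
\newcommand{\End}{{\rm End}}
\newcommand{\Op}{{\rm Op}}
\newcommand{\tp}{{\rm top}}

\begin{document}

\begin{abstract}
We prove that, for a polarized variation of Hodge structure over a compact K\"ahler manifold, only finitely many irreducible representations of the monodromy group have non-zero first cohomology, unless some simple factor is unitary, has a period map of rank one, or has a complex ball as its period domain. For integral variations, unitary factors are allowed. Up to finitely many weights, this extends Raghunathan's vanishing theorem from Hermitian lattices to monodromy groups. It follows that the associated relative Malcev completion is finitely presented.
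\end{abstract}

\maketitle

\section{Introduction}
A graded-polarizable variation of mixed Hodge structure (VMHS) over a compact K\"ahler manifold $M$ is an iterated extension of polarized variations of Hodge structure (VHSs). Fix a VHS with algebraic monodromy group $G$. Each irreducible representation $V_\lambda$ of $G$ gives a VHS $\E_\lambda$. The iterated extensions of the $\E_\lambda$ are controlled by Hain's relative Malcev completion \cite{Hai}, or equivalently by the $1$-minimal model from which Kasuya constructs VMHSs in \cite{Kas}. The first stage of this model is
\[
\V_{1}=\bigoplus_{\lambda}H^{1}(M,\E_{\lambda}^{\ast})\otimes V_{\lambda}.
\]
The sum runs over infinitely many $\lambda$. In this paper we show that, apart from a few geometric exceptions, only finitely many of its terms are non-zero.

\subsection{Prototype}
We begin with the setting of \cite{Kas}. Let $\E_0$ be a real VHS over $M$ with fiber $V_0$ and polarization $S$. Suppose that its monodromy $\rho$ has Zariski-dense image in $T={\rm Aut}(V_0,S)$.

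\begin{prothm}
Assume that the period map of $\E_0$ has rank at least $2$ at some point, and that $T$ is not an orthogonal group in four variables. Then $\V_1$ is finite-dimensional.
\end{prothm}

\begin{remark}
In \cite[Section 8.2]{Kas}, the finite-dimensionality of $\V_1$ is what makes every stage of the $1$-minimal model produce a VMHS. It is proved there when ${\rm im}\,\rho$ is a cocompact lattice in $T\not\cong O(m,1)$ and $H^1(\ker\rho,\R)$ is finite-dimensional. We assume nothing about the kernel, and the image may be thin or non-discrete.
\end{remark}

\subsection{Main theorems}
Let $G$ be a connected semisimple complex algebraic group and $\rho:\pi_1(M)\to G$ a homomorphism with Zariski-dense image. We say that $\rho$ \emph{is a VHS} if the local system of some faithful representation of $G$ underlies a polarized complex VHS. Then each simple factor $G_j$ of the adjoint group has its own period map. Let $r_j$ be the generic rank of this map.

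\begin{definition}
The factor $G_j$ is \emph{unitary} if $r_j=0$. It is \emph{of ball type} if $G_j=PGL_{n+1}$ and the Hodge decomposition of $\C^{n+1}$ has exactly two pieces, of adjacent degrees, one of which is a line. It is \emph{exceptional} if $r_j=1$ or if it is of ball type. We call $\rho$ \emph{integral} if $G$ has a $\Q$-structure for which ${\rm im}\,\rho$ lies in an arithmetic subgroup.
\end{definition}

For example, the monodromy of a smooth projective family over $M$ is an integral VHS, after passing to a finite cover of $M$.

\begin{thmA}
Let $M$ be a compact K\"ahler manifold and $\rho$ a VHS as above with no exceptional factor. Assume that $\rho$ is integral or has no unitary factor. Then there is a finite set $\mathcal S$ of dominant weights such that
\[
H^1(M,\E_\lambda)=0\qquad\text{for all }\lambda\notin\mathcal S.
\]
If $M$ is projective, $\mathcal S$ can be chosen so that this holds on all finite \'etale covers of $M$ simultaneously.
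\end{thmA}

We deduce this from a statement which also covers factors of ball type. Norms of weights are taken with respect to the Killing form.

\begin{thmB}
Let $M$ be projective and $\rho$ a VHS with $r_j\neq1$ for all $j$. Let $\lambda_k$ be dominant weights with $|\lambda_k|\to\infty$, and $\U_k$ unitary local systems of finite rank, such that $H^1(M,\E_{\lambda_k}\otimes\U_k)\neq0$. Suppose that $\lambda_k/|\lambda_k|$ converges, and let $\xi_0$ be the component of the limit in the non-unitary factors. If $\xi_0\ne0$, then $\xi_0$ lies in a single factor, this factor is of ball type, and $\xi_0$ is a multiple of the fundamental weight $\varpi_1$ or $\varpi_n$.
\end{thmB}

\begin{remark}
Both kinds of exceptional factor give real exceptions. On a curve of genus at least $2$, the Euler characteristic shows that $H^1(M,\E_\lambda)\neq0$ for every $\lambda$. For suitable compact arithmetic ball quotients, each $V_{k\varpi_1}$ has non-zero first cohomology on some finite cover (\cite{Kaz}, \cite[Chapter VIII]{BW}). We do not treat non-compact $M$ or factors of rank one which do not come from curves, and our proof gives no bound for $\mathcal S$.
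\end{remark}

\begin{remark}
The closest earlier result is Raghunathan's theorem \cite{Rag}. For an irreducible cocompact lattice, it shows that first cohomology can occur only for $SO(n,1)$ and $SU(n,1)$, and only for multiples of one weight or its dual. Its proof depends on the homogeneity of the symmetric space. Hain \cite{Hai2} determined the first cohomology of moduli spaces of curves with symplectic coefficients by using Johnson's work on Torelli groups. Nori's connectivity theorem \cite{Nor} treats fixed coefficients over families of sufficiently high degree. For rank one local systems, the principle that infinitely many non-zero $H^1$ must have a geometric cause is due to Green--Lazarsfeld \cite{GL} and Beauville \cite{Bea}. Theorem B is a counterpart of that principle for semisimple groups.
\end{remark}

We prove Theorem B on a surface in the following steps.
\begin{itemize}
\item From harmonic forms with values in $\E_{\lambda_k}\otimes\U_k$ we construct a non-zero closed $2$-current on a bundle of adjoint orbits. It is supported where the orbit is orthogonal to the Higgs field.
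\item Closedness forces the complexified support to contain flat submanifolds of codimension at most $2$.
\item Outside the ball case, these submanifolds are atypical intersections. The Ax--Schanuel theorem of \cite{BCFN} then shows that the current lies over countably many curves.
\item We rule this out by comparing the positivity of the current with the negativity of the kernel of the Higgs field.
\end{itemize}

\begin{remark}
The use of Toeplitz operators on coadjoint orbits for flat bundles of large weight is due to Bismut, Ma and Zhang \cite{BMZ}. They prove acyclicity when the orbit is nowhere orthogonal to the Higgs field. This condition never holds for a VHS, and our work concerns the locus where it fails. The second step is modeled on Federer's support theorem \cite{Fed} and on Kohn's method of multipliers \cite{Koh}.
\end{remark}

\subsection{Arrangement of the paper}
Sections \ref{sVHS} and \ref{sRep} contain the preliminaries on Hodge theory and on representations. The main part is Sections \ref{sCur}--\ref{sCurves}. In Section \ref{sCur} we construct the current. In Section \ref{sAS} we show that it lies over countably many curves, and in Section \ref{sCurves} we finish the proof of Theorem B. In Section \ref{sApp} we prove Theorem A and the prototype, and give applications to VMHSs.

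\section{Variations of Hodge structures}\label{sVHS}
\subsection{Hodge data}\label{data}
Let $\rho$ be a VHS and put $\Gamma=\pi_1(M)$. We recall the standard description of $\rho$ from \cite[Sections 1, 2 and 4]{Sim}.

Let $K\subset G$ be a maximal compact subgroup, $\g={\rm Lie}\,G$ and $\fp=\sqrt{-1}\,{\rm Lie}\,K$. The Killing form $\langle\,,\rangle$ is complex bilinear on $\g$ and positive definite on $\fp$. The flat $G$-bundle has a real-analytic reduction to $K$ with a connection $\nabla$. Let $\bp\subset\bg$ be the bundles associated with $\fp\subset\g$. The flat connection is
\[
D=\nabla+\psi,\qquad \psi=\theta+\theta^{\ast}\in A^1(M,\bp).
\]
There is a $\nabla$-parallel section $Y$ of $\bp$ whose adjoint action has eigenbundles $\bg^p$ $(p\in\Z)$, and
\[
\theta\in A^{1,0}(M,\bg^{-1}),\qquad d_\nabla\theta=0,\qquad[\theta,\theta]=0.
\]
The filtration $F^p=\bigoplus_{q\ge p}\bg^q$ is holomorphic, and $F'^p=\bigoplus_{q\le-p}\bg^q$ is antiholomorphic. The component $\theta_j$ of $\theta$ is the differential of the period map of $G_j$. For any representation of $G$, the associated bundle $\E$ is a polarized VHS, and its Hodge decomposition $\E=\bigoplus\E^p$ is given by the eigenvalues of $Y$.

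We use two standard facts about polarized VHSs on compact K\"ahler manifolds.
\begin{enumerate}
\item[(H1)] Global flat sections are $\nabla$-parallel and are killed by $\psi$. Their Hodge components are flat.
\item[(H2)] On a curve, a line subsheaf of $(\E,\nabla^{0,1})$ which is killed by $\theta$ has degree $\le0$.
\end{enumerate}

\subsection{Harmonic forms}
Fix a K\"ahler form $\kappa$ on $M$. In estimates, $A$ denotes a constant which depends only on $M$, $\kappa$ and $\rho$.

\begin{lemma}\label{harm}
Let $\lambda\neq0$, let $\U$ be a unitary local system, and put $\E=\E_\lambda\otimes\U$. If $H^1(M,\E)\ne0$, then there are $p$ and forms $a\in A^{1,0}(M,\E^p)$, $b\in A^{0,1}(M,\E^{p+1})$, not both zero, such that $\alpha=a+b$ and $\beta=a-b$ satisfy
\[
(\nabla+\psi)\alpha=0,\qquad(\nabla-\psi)\beta=0,\qquad\|\psi\otimes\alpha\|_{L^2}^2\le A|\lambda|\,\|\alpha\|_{L^2}^2.
\]
\end{lemma}
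\begin{proof}
By the K\"ahler identities (\cite{Zuc}, \cite[Section 2]{Sim}), there is a non-zero harmonic form $\alpha=a+b$ of a single Hodge type. It is killed by $\nabla^{1,0}+\theta^\ast$ and by $\nabla^{0,1}+\theta$. Separating types gives
\[
\nabla^{1,0}a=\theta a=0,\quad\nabla^{0,1}b=\theta^\ast b=0,\quad\nabla^{0,1}a+\theta b=0,\quad\nabla^{1,0}b+\theta^\ast a=0.
\]
These imply the first two equations.

Let $e_i$ be a real orthonormal frame of $TM$. The operators $\psi(e_i)$ are Hermitian. Expanding the Laplacian of $D=d_\nabla+\psi\wedge$ gives
\[
\Delta_D=d_\nabla d_\nabla^\ast+d_\nabla^\ast d_\nabla+\sum_i\psi(e_i)^2+R.
\]
The first-order cross terms cancel, so $R$ has order zero and is linear in $\nabla\psi$ and the $[\psi(e_i),\psi(e_l)]$. These are sections of $\bg$, so they act with norm at most $A|\lambda|$. Now pair $\Delta_D\alpha=0$ with $\alpha$.
\end{proof}

\section{Representations and adjoint orbits}\label{sRep}
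\subsection{Highest weight vectors}
We regard weights as elements of $\fp$ by the Killing form. Give $V_\lambda$ a $K$-invariant Hermitian product $(\,,)$, and let $v_\lambda$ be a unit highest weight vector. With Haar probability measure on $K$, Schur orthogonality reads
\[
\dim V_\lambda\int_K|(v,uw)|^2du=|v|^2|w|^2.
\]

\begin{lemma}\label{coh}
For $v\in V_\lambda$ and $N\in\fp$,
\[
\dim V_\lambda\int_K\langle\Ad_u\lambda,N\rangle^2\,|(v,uv_\lambda)|^2du\le2|Nv|^2+A|\lambda|\,|N|^2|v|^2.
\]
\end{lemma}
\begin{proof}
Decomposing $\Ad_{u^{-1}}N$ into root vectors, we get
\[
(Nv,uv_\lambda)=\langle\Ad_u\lambda,N\rangle(v,uv_\lambda)+\sum_{\gamma>0}c_\gamma(u)(v,ue_{-\gamma}v_\lambda),\qquad|c_\gamma(u)|\le A|N|.
\]
Since $|e_{-\gamma}v_\lambda|^2\le A|\lambda|$, the lemma follows from Schur orthogonality.
\end{proof}

\subsection{Linear sections of adjoint orbits}
Let $\xi\in\g$ be a semisimple element whose components in the simple factors are all non-zero. Let $\OO\subset\g$ be its adjoint orbit.

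\begin{lemma}\label{div}
Let $\fa\subset\g$ be a $2$-dimensional subspace which projects injectively to each simple factor. Suppose that $\OO\cap\fa^\perp$ has a component of codimension $\le1$ in $\OO$. Then $\g=\mathfrak{sl}_{n+1}$, the element $\xi$ has an eigenvalue of multiplicity $n$, and the non-zero elements of $\fa$ are matrices of rank one with a common kernel or a common image.
\end{lemma}
\begin{proof}
We may take $G$ simply connected. Then $\C[G]$ is factorial and its units are constant. For $N\in\fa$ put $f_N(g)=\langle\Ad_g\xi,N\rangle$, which is non-zero if $N\ne0$. By assumption there is an irreducible $q\in\C[G]$ with $f_N=q\,h_N$ for all $N\in\fa$. The map $N\mapsto h_N$ is linear and injective, so $h_N$ is non-constant for general $N$.

The centralizer $G_\xi$ is connected and fixes $f_N$ under right translation. Hence $q$ and $h_N$ are eigenfunctions of $G_\xi$, with characters $\chi$ and $\chi^{-1}$. In particular they are eigenfunctions of the center of $G$.

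Write $\C[G]=\bigoplus_\mu\C[G]_\mu$, where $\C[G]_\mu$ is spanned by the matrix coefficients of $V_\mu$. Fix a simple factor $\g_j$. Order the weights lexicographically by their coordinates in the basis of simple roots, listing those of $\g_j$ first. For $f\neq0$, let $\tp(f)$ be the largest $\mu$ for which $f$ has a non-zero component in $\C[G]_\mu$. The associated graded ring is a domain (see \cite{Pop}), so $\tp(ff')=\tp(f)+\tp(f')$.

Now $\tp(f_N)$ is the highest root of $\g_j$. So this root is the sum of the two non-zero dominant weights $\tp(q)$ and $\tp(h_N)$. The highest root is a fundamental weight, except in type $A_n$, where it is $\varpi_1+\varpi_n$, and in type $C_n$, where it is $2\varpi_1$. Thus $\g_j$ has one of these types. Moreover, the class of $\tp(q)$ modulo the root lattice is non-trivial on $\g_j$ and trivial on the other factors. This class is determined by the central character of $q$, so it does not depend on $j$. Hence $\g$ is simple.

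The weights $\tp(q)$ and $\tp(h_N)$ are minuscule, so they are the least dominant weights in their classes. Therefore $q$ is a sum of matrix coefficients of $V$, where $V$ is the standard representation or its dual, and $h_N$ is a sum of matrix coefficients of $V^\ast$. Since $G_\xi$ contains a maximal torus and the weights of $V$ have multiplicity one,
\[
q(g)=w(gv),\qquad h_N(g)=(gv')(u_N).
\]
Here $v\in V$ and $v'\in V^\ast$ are weight vectors of opposite weights, $w\in V^\ast$, and $u_N\in V$ depends linearly and injectively on $N$. So $v'(v)\ne0$ and
\[
f_N(g)={\rm tr}\bigl(\Ad_g(v\otimes v')\circ(u_N\otimes w)\bigr).
\]
The left side is a matrix coefficient of the adjoint representation alone.

In type $C_n$ with $n\ge2$, we have $\End(V)=\g\oplus\bigwedge^2_0V\oplus\C$. The component of $v\otimes v'$ in $\bigwedge^2_0V$ is non-zero, so that of $u_N\otimes w$ vanishes. Identifying $V^\ast$ with $V$, this means $u_N\wedge w=0$ for all $N$. This contradicts $\dim\fa=2$.

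In type $A_n$, we have $\End(V)=\g\oplus\C$. We get $w(u_N)=0$. We also get that $N$ is a multiple of $u_N\otimes w$ and that $\xi$ is a multiple of the trace-free part of $v\otimes v'$.
\end{proof}

Now let $\g=\bigoplus\g^p$ be a grading of $\g$. Let $L\subset G$ be the connected subgroup with Lie algebra $\fl=\g^0$.

\begin{lemma}\label{codim}
Let $\fa\subset\g^{-1}$ and $\fa'\subset\g^1$ be $2$-dimensional abelian subspaces. Suppose that $\fl,\fa,\fa'$ generate $\g$, and that $\OO\cap\fa^\perp$ and $\OO\cap\fa'^\perp$ have pure codimension $2$ in $\OO$. Then
\[
\mathcal Z(\fa,\fa')=\{(\eta,l)\in\OO\times L:\ \eta\perp\fa,\ \ \eta\perp\Ad_l\fa'\}
\]
has codimension at least $3$ in $\OO\times L$.
\end{lemma}
\begin{proof}
Suppose that it has a component $\mathcal Z$ of codimension $\le2$. Then $\mathcal Z=\mathcal Z_1\times L$ for a component $\mathcal Z_1$ of $\OO\cap\fa^\perp$. In the same way, $\mathcal Z=\{(\Ad_l\eta,l):\eta\in\mathcal Z_1',\ l\in L\}$ for a component $\mathcal Z_1'$ of $\OO\cap\fa'^\perp$. Hence $\mathcal Z_1=\mathcal Z_1'$, and this set is $L$-invariant.

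Since $\fa$ is abelian, the connected group $\exp\fa$ preserves $\OO\cap\fa^\perp$ and each of its components. The same holds for $\fa'$. So the stabilizer of $\mathcal Z_1$ contains $L$, $\exp\fa$ and $\exp\fa'$, and therefore equals $G$. This is impossible because $\mathcal Z_1\neq\OO$.
\end{proof}

\section{The limit current}\label{sCur}
\subsection{Assumptions}
In Sections \ref{sCur}--\ref{sCurves} we use the hypotheses of Theorem B and assume $\xi_0\ne0$. We replace $M$ by a general complete intersection surface. By the Lefschetz theorem this does not change $\pi_1(M)$, and hence does not change any $H^1$. Each $r_j$ is now $0$ or $2$. We choose $\kappa$ in an integral class.

\subsection{Construction}
Let $\pi:\bp\to M$ be the projection. The Lie algebra of $K$ acts on functions on a fiber of $\bp$ by vector fields. We extend this action complex linearly to $\bg$, so that $N\cdot\langle\,\cdot\,,N'\rangle=\langle\,\cdot\,,[N,N']\rangle$. For a smooth function $f$ on the total space of $\bp$, put
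\[
Df=\nabla f+\psi\cdot f.
\]
This is a section of $\pi^\ast T^\ast_\C M$. The operator $D$ is a derivation, and it is tangent to each bundle of $K$-orbits in $\bp$. If $N$ is a flat local section of $\bg$, then $D\langle\,\cdot\,,N\rangle=0$.

Define an endomorphism of $\E_{\lambda_k}\otimes\U_k$ fiberwise by
\[
\Op_k(f)=\dim V_{\lambda_k}\int_Kf\bigl(\Ad_u\lambda_k/|\lambda_k|\bigr)\,{\rm pr}_{uv_{\lambda_k}}\,du\ \otimes\ {\rm id},
\]
where ${\rm pr}_v$ is the orthogonal projection onto $\C v$. Then $\Op_k(1)={\rm id}$, and $\Op_k(f)\ge0$ for $f\ge0$. By $K$-equivariance, $[D,\Op_k(f)]=\Op_k(Df)$.

Take $\alpha_k=a_k+b_k$ and $\beta_k=a_k-b_k$ from Lemma \ref{harm}. We define a smooth $2$-form on $M$ by
\[
\Phi_k(f)=\sqrt{-1}\,\bigl(\Op_k(f)\alpha_k\wedge\beta_k\bigr),
\]
where $(v\otimes\gamma\wedge v'\otimes\gamma')=(v,v')\,\gamma\wedge\bar\gamma'$. For forms $\gamma_i$ on $M$ we put $\Phi_k(\sum f_i\gamma_i)=\sum\gamma_i\wedge\Phi_k(f_i)$. Since $\psi$ is Hermitian, the pairing is flat when the first variable carries $\nabla+\psi$ and the second carries $\nabla-\psi$. Hence
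\[
d\Phi_k(f)=\Phi_k(Df).
\]
The $(1,1)$-part of $\Phi_k(f)$ is
\[
\sqrt{-1}\,(\Op_k(f)a_k\wedge a_k)-\sqrt{-1}\,(\Op_k(f)b_k\wedge b_k),
\]
which is semipositive for $f\ge0$. So $f\mapsto\int_M\Phi_k(f)\wedge\kappa$ is a positive measure $m_k$ on the unit ball bundle of $\bp$. Its mass is a fixed multiple of $\|\alpha_k\|^2$, and we normalize the mass to be $1$. By the Cauchy--Schwarz inequality, all coefficients of $\Phi_k$ are measures bounded by $Am_k$.

After passing to a subsequence, $m_k$ converges weakly to a probability measure $m$, and $\Phi_k(f)$ converges to a current $\Phi(f)$ for every $f$. We have $\Phi=\varphi\,m$ for a bounded Borel section $\varphi$ of $\pi^\ast\bigwedge^2T^\ast_\C M$. Lemmas \ref{harm} and \ref{coh} give
\[
\int\sum_i\langle\xi,\psi(e_i)\rangle^2\,dm_k(\xi)\le A/|\lambda_k|\longrightarrow0.
\]
So $\langle\xi,\psi\rangle=0$ on the support of $m$.

This equation involves only those factors which are non-unitary and in which $\xi_0$ has a non-zero component. We push $\Phi_k$ and $\Phi$ forward to these factors. \emph{From now on $G$ denotes their product}, and the notation of Section \ref{data} refers to this group. Thus $G$ is adjoint, every $r_j$ equals $2$, and every component of $\xi_0$ is non-zero. After a dilation we have $|\xi_0|=1$. Let $Z\subset\bp$ be the bundle with fiber $\Ad_K\xi_0$. It is a compact real-analytic manifold.

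\begin{proposition}\label{props}
The limit has the following properties.
\begin{enumerate}
\item $d\Phi(f)=\Phi(Df)$ for all smooth $f$.
\item For $m$-almost every $z$, the form $\varphi(z)^{1,1}$ is semipositive and non-zero.
\item $m$ is carried by $\{\xi\in Z:\langle\xi,\theta\rangle=\langle\xi,\theta^\ast\rangle=0\}$ and is invariant under $\exp(\sqrt{-1}\,\R Y)$.
\item $\omega=\Phi(1)$ is a closed positive $(1,1)$-current with trace measure $\pi_\ast m$. Its class is nef and non-zero.
\end{enumerate}
\end{proposition}
\begin{proof}
Only the invariance in (3) and statement (4) remain to be proved. The forms $a_k$ and $b_k$ take values in eigenbundles of $Y$, so $m_k$ is invariant. These eigenbundles are orthogonal, so $\Phi_k(1)$ is a closed semipositive form of type $(1,1)$.
\end{proof}

\subsection{A support lemma}
\begin{lemma}\label{supp}
Let $f$ be a smooth real function on an open subset of $Z$. Then $Df\wedge\varphi=0$ at $m$-almost every point of $\{f=0\}$.
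\end{lemma}
\begin{proof}
Choose $\chi\in C_c^\infty(\R)$ with $\chi(0)=0$ and $\chi'(0)=1$, and put $f_\epsilon=\epsilon\chi(f/\epsilon)$. As $\epsilon\to0$, we have $f_\epsilon\to0$ uniformly, and $Df_\epsilon\to1_{\{f=0\}}Df$ pointwise and locally boundedly. Apply Proposition \ref{props}(1) to $gf_\epsilon$, where $g$ is any test function. In the limit we get $\Phi(g\,1_{\{f=0\}}Df)=0$.
\end{proof}

\section{Atypical intersections}\label{sAS}
\subsection{Summary of this section}
From now on we suppose that the conclusion of Theorem B is false. The goal of this section is the following statement.

\begin{proposition}\label{carried}
The measure $\pi_\ast m$ is carried by a countable union of algebraic curves.
\end{proposition}

We first describe three kinds of special points of $M$. We then show that almost every point is of one of these kinds.

\subsection{Degenerate points of the Higgs field}
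Fix $Y_0\in\g$ in the conjugacy class of $Y$. It defines a grading $\g=\bigoplus\g^p$ and a group $L$ as in Lemma \ref{codim}. For $x\in M$, identify $(\bg_x,Y_x)$ with $(\g,Y_0)$, and put
\[
\fa_x=\theta(T^{1,0}_xM)\subset\g^{-1},\qquad\fa_x^\ast=\theta^\ast(T^{0,1}_xM)\subset\g^1.
\]
These are abelian subspaces, well defined up to $L$. Let $\OO=\Ad_G\xi_0$.

\begin{lemma}\label{open}
There is a non-empty Zariski-open set $M^\circ\subset M$ on which every $\theta_j$ is injective, and such that $\fa_x$ and $\fa_{x'}^\ast$ satisfy the hypotheses of Lemma \ref{codim} for all $x,x'\in M^\circ$.
\end{lemma}
\begin{proof}
Since $r_j=2$, each $\theta_j$ is injective on a Zariski-open set.

The $L$-module $\g^{-1}$ is multiplicity free, so it has finitely many submodules. Hence there is a submodule $\fn$ which contains every $\fa_x$ and is generated by $\fa_x$ for $x$ in a Zariski-open set. The subalgebra generated by $\fl$, $\fn$ and $\fn^\ast$ defines a subbundle of $\bg$ which is preserved by $\nabla$ and by $\psi$. By Zariski density it is an ideal. It contains a Cartan subalgebra, so it equals $\g$.

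It remains to check the codimension condition. By Lemma \ref{div}, it can fail only if $\g=\mathfrak{sl}(V)$, $\xi_0$ is a multiple of $\varpi_1$ or $\varpi_n$, and $\fa_x$ consists of rank one maps with a common kernel or a common image. The condition on $\fa_x$ is Zariski closed where $\theta$ is injective. Suppose that it holds for all such $x$. We will show that $G$ is of ball type, contrary to our supposition.

After dualizing we may write, in local coordinates, $\theta(\partial_i)=u\otimes w_i$ with $w_1,w_2$ linearly independent. Since $\theta$ has degree $-1$, there is $p$ with $u\in V^{p-1}$ and $w_i\in(V^p)^\ast$. The line $\C u$ is the image of $\theta$, so it is preserved by $\nabla^{0,1}$. The equation $d_\nabla\theta=0$ gives
\[
\nabla_{\partial_1}u\otimes w_2\equiv\nabla_{\partial_2}u\otimes w_1\pmod{u\otimes V^\ast}.
\]
So $\C u$ is also preserved by $\nabla^{1,0}$. Therefore $\C u\oplus V^p$ is preserved by $\nabla$, $\theta$ and $\theta^\ast$. This subspace is canonically defined over a Zariski-open set, so it is invariant under the monodromy. Hence $V=\C u\oplus V^p$, and $G$ is of ball type.
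\end{proof}

\subsection{Special curves}
We call an irreducible curve in $M$ \emph{special} if the monodromy of its normalization is not Zariski dense in $G$. Recall that a dominant morphism of smooth varieties has image of finite index on fundamental groups. Since $G$ is connected, this preserves Zariski density.

\begin{lemma}\label{count}
There are at most countably many special curves.
\end{lemma}
\begin{proof}
Otherwise, special curves are Zariski dense in some irreducible subvariety of positive dimension of the Hilbert scheme. Over an open subset of it, their normalizations form a smooth projective family whose total space dominates $M$. The monodromy of the total space is Zariski dense, and that of a fiber is a normal subgroup of it. So the Zariski closure of the monodromy of a fiber is a proper normal subgroup of $G$. It has trivial image in some $G_j$. By (H1), $\theta_j$ vanishes along the fibers, which contradicts $r_j=2$.
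\end{proof}

\subsection{Real points of correspondences}
On the universal cover $\tilde M$ we trivialize $\bg$ by flat sections. Then $F_x$ and $F'_x$ are filtrations of $\g$. Let $\mathcal I$ be the set of isomorphisms $\iota:\g_j\to\g_i$ between simple factors (possibly $i=j$) for which the group
\[
\{(\gamma,\gamma')\in\Gamma\times\Gamma:\ \Ad_{\rho(\gamma)}\circ\iota=\iota\circ\Ad_{\rho(\gamma')}\}
\]
has Zariski-dense image in $G_j$ under the second projection. Such an $\iota$ is determined by finitely many of these pairs, so $\mathcal I$ is countable. Let $R_\iota\subset M^\circ$ be the image of the set of points $x\in\tilde M$ over $M^\circ$ with
\[
\iota(F'_x\cap\g_j)=F_x\cap\g_i.
\]

\begin{lemma}\label{real}
Each $R_\iota$ has measure zero for $\pi_\ast m$.
\end{lemma}
\begin{proof}
The right side of the equation is a holomorphic immersion in $x$, and the left side is antiholomorphic. So $R_\iota$ is covered by countably many sets $\{f_1=f_2=0\}$, where $f_1,f_2$ are complex functions with $\partial f_1\wedge\partial f_2\ne0$. Apply Lemma \ref{supp} to their real and imaginary parts and push forward to $M$. This gives $df_1\wedge\omega=df_2\wedge\omega=0$ on such a set. Since $\omega$ has type $(1,1)$, we get $\partial f_1\wedge\omega=\partial f_2\wedge\omega=0$. Hence $\omega=0$ on this set.
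\end{proof}

\subsection{Flat submanifolds in the support}
Let $\bar M$ be the conjugate variety of $M$. We view $M$ as the diagonal $\{(x,\bar x)\}$ of $M\times\bar M$.

Trivialize $\bg$ by flat sections over a small ball $B\subset M$. Then $Z|_B$ is a maximal totally real analytic submanifold of $B\times\bar B\times\OO$. So real-analytic functions on $Z$ extend locally to holomorphic functions. Under this extension, $D$ becomes the differential along $B\times\bar B$. Indeed, both are derivations, and they agree on functions on $B$ and on the flat linear coordinates of $\g$.

For $(x,\bar x')$ near the diagonal, the filtrations $F_x$ and $F'_{x'}$ are opposite. The holomorphic extension of $\theta$ is obtained by lifting $\theta_x\in\Omega^1_M\otimes F^{-1}_x/F^0_x$ to $F_x^{-1}\cap F'^1_{x'}$. That of $\theta^\ast$ is obtained by lifting $\theta^\ast_{x'}\in\Omega^1_{\bar M}\otimes F'^{-1}_{x'}/F'^0_{x'}$ to $F'^{-1}_{x'}\cap F^1_x$. We denote these extensions by $\theta(x,x')$ and $\theta^\ast(x,x')$.

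\begin{lemma}\label{leaf}
Let $\mathcal B\subset M$ be a Borel set with $\pi_\ast m(\mathcal B)>0$. Then there are $x_0\in\mathcal B$, $\xi\in\OO$ and a germ of complex submanifold $\Sigma\subset M\times\bar M$ at $(x_0,\bar x_0)$ such that:
\begin{enumerate}
\item $\dim\Sigma\ge2$, and both projections of $\Sigma$ are non-constant;
\item $\langle\xi,\theta(x,x')\rangle=\langle\xi,\theta^\ast(x,x')\rangle=0$ for all $(x,\bar x')\in\Sigma$, as covectors on the whole of $T_xM$ and $T_{\bar x'}\bar M$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $m'$ be the restriction of $m$ to $\pi^{-1}(\mathcal B)$. Consider connected real-analytic submanifolds $\Lambda=\{f_1=\dots=f_c=0\}$ of small open subsets of $Z$, where the $df_i$ are independent. Choose one of least dimension with $m'(\Lambda)>0$. A proper analytic subset of $\Lambda$ is a countable union of such submanifolds of smaller dimension, so it is $m'$-null. In particular, $\langle\,\cdot\,,\theta\rangle$ and $\langle\,\cdot\,,\theta^\ast\rangle$ vanish identically on $\Lambda$.

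At almost every point of $\Lambda$ we have $\varphi\neq0$, and $Df_i\wedge\varphi=0$ for all $i$ by Lemma \ref{supp}. A non-zero $2$-form is divisible by at most two independent $1$-forms. So the rank of $(Df_1,\dots,Df_c)$ is at most $2$ almost everywhere, and hence everywhere on $\Lambda$. Let $r\le2$ be its maximum on $\Lambda$. Choose $z=(x_0,\xi)\in\Lambda$ over $\mathcal B$ at which the rank is $r$, all $Df_i\wedge\varphi(z)$ vanish, and $\varphi(z)^{1,1}\ne0$.

Let $\Lambda_\C\subset B\times\bar B\times\OO$ be the complexification of $\Lambda$ near $z$. The kernel of the differential of the projection $\Lambda_\C\to\OO$ is $\bigcap\ker Df_i$, which has constant dimension $4-r$ near $z$. So the fiber through $z$ is $\Sigma\times\{\xi\}$ for a complex submanifold $\Sigma$ of dimension $4-r$. Property (2) follows by analytic continuation from $\Lambda$.

If a projection of $\Sigma$ were constant, then $r=2$, and the $Df_i(z)$ would all be of type $(1,0)$ or all of type $(0,1)$. Then $\varphi(z)$ would be of type $(2,0)$ or $(0,2)$, contrary to the choice of $z$.
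\end{proof}

\subsection{Proof of Proposition \ref{carried}}
We use the following case of the Ax--Schanuel theorem of Bl\'azquez-Sanz, Casale, Freitag and Nagloo. It generalizes the theorem of Bakker and Tsimerman \cite{BT} and does not require the monodromy to be discrete.

\begin{theorem}[{\cite[Theorem A]{BCFN}}]\label{AS}
Let $H$ be a connected semisimple group. Let $P\to X$ be a flat principal $H$-bundle with Zariski-dense monodromy over a smooth projective variety. Let $\mathcal W\subset P$ be an irreducible algebraic subvariety, and $\Sigma$ an irreducible analytic subset of the intersection of $\mathcal W$ with a horizontal leaf. If ${\rm codim}_P\mathcal W>\dim X-\dim\Sigma$, then the projection of $\Sigma$ lies in an irreducible closed subvariety $S\subset X$ such that the monodromy of the smooth locus of $S$ is not Zariski dense in $H$.
\end{theorem}

Let $\mathcal N$ be the union of $M\setminus M^\circ$, the special curves and the sets $R_\iota$. By Lemmas \ref{count} and \ref{real}, it suffices to prove that $\pi_\ast m(M\setminus\mathcal N)=0$. Suppose not, and apply Lemma \ref{leaf} to $\mathcal B=M\setminus\mathcal N$.

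\emph{Step 1: $\Sigma$ is atypical.} Let $P\to M$ and $P'\to\bar M$ be the flat $G$-bundles of frames $\g\to\bg_x$. They are algebraic, and $P\times P'$ has Zariski-dense monodromy in $G\times G$. Let $\mathcal W\subset P\times P'$ be the set of pairs $(p,p')$ over $M^\circ\times\bar M^\circ$ with the following two properties.
\begin{itemize}
\item The filtrations $p^{-1}F$ and $p'^{-1}F'$ of $\g$ are opposite.
\item $\xi$ is orthogonal to the lifts of $p^{-1}\theta$ and $p'^{-1}\theta^\ast$ determined by these filtrations.
\end{itemize}
This is a locally closed algebraic subset. By Lemma \ref{leaf}(2), it contains the lift of $\Sigma$ to a horizontal leaf.

We compute the codimension of the fiber of $\mathcal W$ over $(x,\bar x')$. Choose frames $p_0$ at $x$ and $p_0'$ at $x'$ in which $Y$ becomes $Y_0$, and write $p=p_0g^{-1}$ and $p'=p_0'g'^{-1}$. Let $N_+$ and $N_-$ be the unipotent groups with Lie algebras $\g^{>0}$ and $\g^{<0}$. The two filtrations are opposite exactly when
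\[
(g,g')=(\gamma n_+,\ \gamma ln_-),\qquad(\gamma,n_+,l,n_-)\in G\times N_+\times L\times N_-,
\]
and this expression is unique. The group $N_+$ acts trivially on $F^{-1}/F^0$, and $N_-$ acts trivially on $F'^{-1}/F'^0$. So the two lifts have images $\Ad_\gamma\fa_x$ and $\Ad_{\gamma l}\fa^\ast_{x'}$. Thus the fiber is the inverse image of $\mathcal Z(\fa_x,\fa_{x'}^\ast)$ under the smooth map
\[
(\gamma,n_+,l,n_-)\longmapsto(\Ad_{\gamma^{-1}}\xi,\,l).
\]
By Lemmas \ref{codim} and \ref{open}, ${\rm codim}\,\mathcal W\ge3>4-\dim\Sigma$.

Apply Theorem \ref{AS} to the closure of a component of $\mathcal W$ containing the lift of $\Sigma$. We obtain a subvariety $S\supset\Sigma$ of $M\times\bar M$ whose connected algebraic monodromy group $H_S$ is a proper subgroup of $G\times G$.

\emph{Step 2: $x_0\in\mathcal N$.} Suppose first that $H_S$ does not map onto one of the two copies of $G$. Then the corresponding projection of $S$ is not dominant. It is not a point, by Lemma \ref{leaf}(1). So it is a special curve, or the conjugate of one, and this curve contains $x_0$. Hence $x_0\in\mathcal N$.

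Suppose next that $H_S$ maps onto both copies. By Goursat's lemma, $H_S$ preserves an isomorphism $\iota$ from a factor $\g_j$ of the second copy to a factor $\g_i$ of the first. Let $\tilde S$ be a finite \'etale cover of a resolution of $S$, chosen so that its algebraic monodromy group is $H_S$. On $\tilde S$, $\iota$ is a flat isomorphism between two irreducible polarized VHSs: the pull-back of $(\bg_j,F')$ from $\bar M$ and the pull-back of $(\bg_i,F)$ from $M$. By (H1) and Schur's lemma, $\iota$ has a single Hodge type. Both gradings are symmetric about $0$, so $\iota$ preserves the degree. Evaluating at a point of $\tilde S$ over $(x_0,\bar x_0)$, we obtain $\iota\in\mathcal I$ with $x_0\in R_\iota$.

In both cases we contradict $x_0\in M\setminus\mathcal N$. \qed

\section{Currents carried by curves}\label{sCurves}
\subsection{Parallel measures}
By Proposition \ref{carried} and Siu's decomposition theorem (see \cite[Chapter III]{Dem}),
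\[
\omega=\sum_jc_j[C_j],\qquad c_j>0,\qquad\sum_jc_j\le\sum_jc_j\,C_j\cdot\kappa=1,
\]
for countably many distinct irreducible curves $C_j$. In this section $j$ indexes these curves. Let $\tilde C_j$ be the normalization of $C_j$.

Apply Lemma \ref{supp} to the real and imaginary parts of a local equation $f$ of $C_j$. It shows that $\varphi$ is a multiple of $\sqrt{-1}\,df\wedge d\bar f$ almost everywhere over $C_j$. So we can disintegrate $m$ and write
\[
\Phi(h)=\sum_j\Bigl(\int h\,d\nu_{j,y}\Bigr)[C_j],
\]
where $\nu_{j,y}$ is a positive measure of mass $c_j$ on the fiber of $Z$ over $y\in\tilde C_j$.

\begin{lemma}\label{par}
The measures $\nu_{j,y}$ can be defined for all $y\in\tilde C_j$ so that they are $\nabla$-parallel along $\tilde C_j$. They are carried by $\{\langle\xi,\psi_y\rangle=0\}$. They are invariant under $\exp(\sqrt{-1}\,\R Y)$, and under $\exp(\sqrt{-1}\,\R\psi(v))$ for all real tangent vectors $v$ of $\tilde C_j$ at $y$.
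\end{lemma}
\begin{proof}
Let $h$ be a polynomial in flat local coordinates of $\bg$. Then $\Phi(h)$ is closed. Its real and imaginary parts become closed positive currents after adding a multiple of $\omega$. By Siu's theorem, $\int h\,d\nu_{j,y}$ is almost everywhere constant on each local branch of $C_j$.

So the moments of $\nu_{j,y}$ are flat sections of the VHSs $({\rm Sym}^n\bg)^\ast$ over the compact curve $\tilde C_j$. By (H1) they are $\nabla$-parallel and killed by $\psi(v)$. A compactly supported measure is determined by its moments. This gives the parallel family and the invariance under $\psi(v)$. The other assertions hold for almost all $y$ by Proposition \ref{props}(3), and then for all $y$ by continuity.
\end{proof}

Call a real linear subspace $\fs\subset\bp_y$ \emph{charged} if $\nu_{j,y}(\fs)>0$. Let $d$ be the least dimension of a charged subspace, over all $j$ and $y$.

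We claim that $d<\dim\fp$. Otherwise $\psi$ vanishes at every point of every $C_j$, by Lemma \ref{par}. The form $\eta=\sqrt{-1}\langle\theta\wedge\theta^\ast\rangle$ is closed and semipositive, and it is positive on $M^\circ$. So $\eta^2>0$ and $\eta\cdot\omega=0$. By the Hodge index theorem, this is impossible for the non-zero nef class $\omega$.

\begin{lemma}\label{sub}
Let $\fs$ be a charged subspace of dimension $d$ at $y\in\tilde C_j$. Then $\fs$ is invariant under ${\rm ad}(\sqrt{-1}\,Y)$. Along any path in $\tilde C_j$, the $D$-parallel transport of $\fs_\C$ is the complexification of the $\nabla$-parallel transport of $\fs$.
\end{lemma}
\begin{proof}
Two distinct subspaces of dimension $d$ meet in a null set. So only finitely many of them have the same mass as $\fs$. Hence $\fs$ is preserved by every connected subgroup of $K$ which preserves $\nu_{j,y}$. By Lemma \ref{par}, this applies to $Y$ and to $\psi(v)$, and it applies equally to each $\nabla$-parallel transport of $\fs$.
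\end{proof}

\subsection{A nef divisor on a covering}
Fix a charged subspace $\fs$ of dimension $d$. Let $e$ be the projection onto $\fs_\C$ which is orthogonal for the Killing form. After lifting the base point to $\tilde M$, we regard $e$ as an element of $\End(\g)$.

The group $G$ does not fix $e$. Otherwise $\fs_\C$ would be an ideal containing an element of $\OO$, so it would equal $\g$, contrary to $d<\dim\fp$.

Let $\Gamma_e\subset\Gamma$ be the stabilizer of $e$. It has infinite index. Let $q:M_e=\Gamma_e\backslash\tilde M\to M$ be the corresponding covering. On $M_e$, $e$ is a flat section of $\End(\bg)$.

For an irreducible component $C$ of $q^{-1}(C_j)$ and a point $y$ of its normalization, put
\[
c(C)=\nu_{j,y}(\bp_y\cap{\rm im}\,e).
\]
If this is positive at one point, then $\bp_y\cap{\rm im}\,e$ has dimension $d$ and its complexification is ${\rm im}\,e$. So by Lemma \ref{sub}, $c(C)$ does not depend on $y$. Moreover, along a curve with $c(C)>0$, the section $e$ is a Hermitian projection which preserves $\bp$ and commutes with ${\rm ad}\,Y$. By construction, $c(C)>0$ for at least one $C$.

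Different points of $M_e$ over the same point of $M$ give different subspaces ${\rm im}\,e$. Hence
\begin{equation}\label{sum}
\sum_{C\subset q^{-1}(C_j)}c(C)\deg(C/C_j)\le c_j.
\end{equation}
So the curves with $c(C)>0$ are compact, and $\sum_Cc(C)\le1$.

Let $s$ be the image of $e$ in $\End(\bg)/F^0\End(\bg)$. It is a holomorphic section over $M_e$, and it vanishes along each $C$ with $c(C)>0$.

The section $s$ is not identically zero. If it were, the $G$-module generated by $e$ would lie in $F^0$. Then $Y$ would act on this module with non-negative eigenvalues and trace zero, hence trivially. Since $Y$ has a non-zero component in each simple factor, $G$ would fix $e$.

Let $\Delta=\sum n(C)C$ be the divisorial part of the zero scheme of $s$, and put
\[
\Theta=\sum c(C)\,C.
\]
The support of $\Theta$ is contained in that of $\Delta$, so both divisors are locally finite.

\begin{lemma}\label{nef}
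If $c(C)>0$, then $\Theta\cdot C\ge0$.
\end{lemma}
\begin{proof}
The function $h_N(\xi)=\langle e\xi,\xi\rangle^N$ on $q^\ast\bp$ satisfies $Dh_N=0$. So the $\Phi_k(h_N)$ are closed smooth forms on $M_e$. They converge to
\[
\Phi(h_N)=\sum_{C'}c_N(C')[C'],\qquad c_N(C')=\int h_N\,d\nu_{j,y},
\]
where $C'$ runs over the components of all the $q^{-1}(C_j)$.

Over $C$ we have $h_N(\xi)=|e\xi|^{2N}\ge0$, so $\int_C\Phi_k(h_N)\ge0$. Pairing with a compactly supported form dual to $C$, we obtain in the limit
\[
\sum_{C'}c_N(C')\;C'\cdot C\ge0.
\]
Suppose that $C'\subset q^{-1}(C_j)$ meets $C$. We can compute $c_N(C')$ at a point of intersection. This shows that $0\le c_N(C')\le c_j$ and that $c_N(C')\to c(C')$ as $N\to\infty$.

For $C_j\ne q(C)$, the sum of the $C'\cdot C$ over $C'\subset q^{-1}(C_j)$ is $C_j\cdot q_\ast C$. This is at most a fixed multiple of $C_j\cdot\kappa$. For $C_j=q(C)$, only finitely many $C'$ meet $C$. So dominated convergence applies and gives the lemma.
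\end{proof}

\begin{lemma}\label{anti}
If $c(C)>0$, then $\Delta\cdot C\le0$.
\end{lemma}
\begin{proof}
In this proof $F^\ast$ denotes the Hodge filtration of $\End(\bg)$. The section $s$ gives a map $\OO_{M_e}(\Delta)\to\End(\bg)/F^0$ which is non-zero on $C$.

Near a general point of $C$, choose coordinates $(z,w)$ with $C=\{w=0\}$. Write $e=e_0+w^n\hat s$, where $n=n(C)\geq1$, and $e_0\in F^0$ and $\hat s$ are holomorphic. From $De=0$ and Griffiths transversality we get
\[
n\hat s+wD_{\partial_w}\hat s\in F^{-1},\qquad D_{\partial_z}\hat s\in F^{-1}.
\]
So on $C$, the section $\hat s$ lies in $F^{-1}$, and its class in $F^{-1}/F^0$ is killed by $\theta(\partial_z)$. Thus, on the normalization of $C$, the line bundle $\OO_{M_e}(\Delta)$ maps non-trivially to the kernel of the Higgs field. The lemma follows from (H2).
\end{proof}

\subsection{Proof of Theorem B}
Since $\sum c(C)\le1$ and $n(C)\ge1$, the ratio $c(C)/n(C)$ attains a maximum $t>0$, and it does so on finitely many curves. The divisor $t\Delta-\Theta$ is effective and contains none of these curves. So for each of them, Lemmas \ref{nef} and \ref{anti} give
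\[
0\le(t\Delta-\Theta)\cdot C=t\,\Delta\cdot C-\Theta\cdot C\le0.
\]
Hence $\Delta\cdot C=0$, and $C$ meets no component of $t\Delta-\Theta$. It follows that $\Delta$ has a compact connected component $\Delta_0$ with $\Delta_0\cdot C=0$ for every component $C$ of $\Delta_0$.

The group $\Gamma_e$ is an intersection of subgroups of finite index. Indeed, the matrix entries of $e$ and of $\rho(\Gamma)$ lie in a finitely generated ring, and we can take the stabilizers of $e$ modulo ideals of finite index. So there is a subgroup $\Gamma_1\supset\Gamma_e$ of finite index such that a neighborhood of $\Delta_0$ embeds in $M_1=\Gamma_1\backslash\tilde M$.

Since $\Gamma_e$ has infinite index, we can choose further subgroups of finite index with $\Gamma_1\supsetneq\Gamma_2\supsetneq\Gamma_3\supset\Gamma_e$. The divisor $\Delta_0$ lifts isomorphically to each of the corresponding coverings. Hence its inverse image under $M_3=\Gamma_3\backslash\tilde M\to M_1$ has at least three connected components, and one of them is the image of $\Delta_0\subset M_e$.

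These components are pairwise disjoint effective divisors of self-intersection zero on the projective surface $M_3$. By the Hodge index theorem their classes are proportional. Totaro proved that three disjoint connected effective divisors with proportional classes are rational multiples of fibers of a morphism onto a curve \cite[Theorem 2.1]{Tot}. So the image of $\Delta_0$ supports a fiber of such a morphism on $M_3$.

The nearby fibers lie in a neighborhood which lifts to $M_e$. Their monodromy therefore fixes $e$. Their images in $M$ are uncountably many special curves, which contradicts Lemma \ref{count}. This proves Theorem B. \qed

\section{Finiteness of extensions}\label{sApp}
We return to the notation of the introduction.

\subsection{Proof of Theorem A}
Suppose first that $M$ is projective and that the statement is false. By Shapiro's lemma, there are weights with $|\lambda_k|\to\infty$ and permutation local systems $\U_k$ such that $H^1(M,\E_{\lambda_k}\otimes\U_k)\ne0$. If there is no unitary factor, this contradicts Theorem B after passing to a subsequence.

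Suppose that $\rho$ is integral. Then $\rho$ and $\U_k$ are defined over $\Q$, so the non-vanishing is preserved when we apply an automorphism of $\C$ to $V_{\lambda_k}$. These automorphisms preserve norms of weights, and they permute transitively the simple factors of each $\Q$-simple factor. Each $\Q$-simple factor contains a non-unitary simple factor, since otherwise the image of $\Gamma$ in it would be discrete and bounded, hence finite. So we may assume that the largest component of $\lambda_k$ lies in a non-unitary factor. Along a subsequence we get $\xi_0\neq0$, which again contradicts Theorem B.

Now let $M$ be compact K\"ahler. Finite \'etale covers and bimeromorphic modifications induce injections on $H^1$. By the theorem of Campana, Claudon and Eyssidieux \cite[Th\'eor\`eme 1]{CCE}, after such a change there is a surjective holomorphic map $f:M\to X$ with connected fibers, where $X$ is smooth and projective, such that $\rho=f^\ast\rho_X$.

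The representation $\rho_X$ has the same image as $\rho$. It is a VHS, because being fixed by Simpson's $\C^\ast$-action can be tested after pull-back by a map which is surjective on $\pi_1$ (see \cite[Section 4]{Sim}). Its factors have the same ranks and types as those of $\rho$. So the theorem holds for $\rho_X$.

Let $X^\circ\subset X$ be the locus over which $f$ is smooth. Exclude the finitely many $\lambda$ for which $\E_\lambda^\ast$ is a constituent of $R^1f_\ast\C|_{X^\circ}$. For the remaining $\lambda$, the Leray spectral sequence shows that any $c\in H^1(M,\E_\lambda)$ restricts over $X^\circ$ to the pull-back of a class $c_0\in H^1(X^\circ,\E_\lambda)$.

Consider a meridian of a divisorial component of $X\setminus X^\circ$. A positive power of it is the image of a meridian in $M$, on which $c$ vanishes. So $c_0$ vanishes on all meridians and extends to $X$. Restriction to a Zariski-open set is injective on $H^1$, so $c$ is the pull-back of this extension. Hence $H^1(M,\E_\lambda)=0$ for all but finitely many $\lambda$. \qed

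\subsection{Proof of the prototype}
After passing to a double cover if necessary, we apply Theorem A to the identity component $G$ of $T(\C)$. An irreducible representation of $G$ occurs in at most two irreducible representations of $T(\C)$, so this suffices.

By the assumptions, $G=Sp_{2g}$ with $g\ge2$ or $G=SO_m$ with $m\ge5$. So there is one simple factor, and its period map has rank at least $2$. Only $SO_6$ has type $A$. In that case $Y$ has integral eigenvalues on $\C^6=\bigwedge^2\C^4$, whereas ball type would give the eigenvalues $\pm\frac12$. So there is no exceptional or unitary factor. \qed

\subsection{Applications to VMHSs}
\begin{corollary}
Under the hypotheses of Theorem A, the Lie algebra $\mathfrak u$ of the pro-unipotent radical of the Malcev completion of $\pi_1(M)$ relative to $\rho$ is finitely presented. Under the hypotheses of the prototype, every stage $\V_1\oplus\dots\oplus\V_n$ of the $1$-minimal model is finite-dimensional, and so defines a real VMHS of finite rank by the construction of \cite[Section 8.2]{Kas}.
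\end{corollary}
\begin{proof}
The abelianization of $\mathfrak u$ is dual to $\V_1$ by \cite{Hai}, so it is finite-dimensional. By formality, $\mathfrak u$ has a presentation with quadratic relations (\cite{Hai}, \cite[Section 6]{Kas}), and the space of these relations is then finite-dimensional. The last assertion follows by induction from $\V_n\subset\sum_{i+j=n}\V_i\wedge\V_j$.
\end{proof}

\begin{corollary}
Under the hypotheses of Theorem A, there is a constant $R$ such that every extension of local systems of $\E_\mu$ by $\E_\lambda$ splits whenever $|\lambda-\mu|>R$.
\end{corollary}
\begin{proof}
If $V_\nu$ occurs in $V_\mu^\ast\otimes V_\lambda$, then $\lambda-\mu$ is a weight of $V_\nu$. So $|\nu|\ge|\lambda-\mu|$. Take $R$ to be the largest norm of an element of $\mathcal S\cup\{0\}$.
\end{proof}

Finally, we obtain a finiteness theorem for normal functions which holds for all tensor constructions at once.

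\begin{corollary}
Let $\mathbf V$ be a polarized integral VHS over a compact K\"ahler manifold. Suppose that its algebraic monodromy group is connected and has no exceptional factor. Then there is a finite set $\mathcal S$ of weights with the following property. Let $\mathbf W$ be a rational VHS obtained from $\mathbf V$ by tensor operations, Tate twists and subquotients, and suppose that $\mathbf W_\C$ contains no $\E_\lambda$ with $\lambda\in\mathcal S$. Then every extension of $\Q(0)$ by $\mathbf W$ in the category of graded-polarizable VMHSs splits. In particular, every normal function with values in such a $\mathbf W$ is torsion.
\end{corollary}
\begin{proof}
Take $\mathcal S$ as in Theorem A and add the weight $0$ to it. Then $H^0(M,\mathbf W)=H^1(M,\mathbf W)=0$. So for an extension $\mathbf H$, the map $H^0(M,\mathbf H)\to\Q(0)$ is bijective. By the theorem of the fixed part \cite{SZ}, $H^0(M,\mathbf H)$ defines a constant sub-VMHS of $\mathbf H$. It splits the extension.
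\end{proof}

\end{document}
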